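\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}
\title[Threshold functions and Cubature formulas]
{Integrating polynomial threshold functions by Cubature formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit cubature formulas with equal weights, that is,
pseudorandom generators, which integrate every polynomial threshold function
of degree $d$ in $n$ variables up to an error $\varepsilon$. The seed length is
$O(d\log n)+O_d(\log^{d+2}(1/\varepsilon))$, both on the discrete cube and for
the Gaussian measure. To our knowledge, a seed length polylogarithmic in
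$n/\varepsilon$ was known only for $d=1$ on the cube and for $d\leq2$ in
Gaussian space. The proof represents the Greeks of a diffusion by signed
cubature formulas, whose second moments can be bounded with no non-degeneracy
assumption. The method also covers polynomials modulo any integer.
\end{abstract}
\subjclass[2020]{68Q87, 65D32, 60E15}
\keywords{Cubature formulas, Greeks, pseudorandom generators, polynomial
threshold functions, bounded independence}
\maketitle

\section{Introduction}

A cubature formula replaces a measure by finitely many nodes while keeping the
integrals of a prescribed class of functions. Lyons and Victoir \cite{LV} showed
that matching finitely many moments on each short time step of a diffusion
suffices to integrate functions far rougher than polynomials. Teichmann
\cite{Tei} extended their method to derivatives with respect to the initial
value, the Greeks. He observed that a Greek, scaled by the right power of
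$\sqrt t$, is given asymptotically by a universal weight of bounded second
moment, even for a degenerate diffusion, and that it can then be evaluated by a
cubature formula with weights of both signs.

Similar formulas appear here in a problem in the theory of derandomization. A
\emph{threshold function of degree $d$} is a function $1_{\{p\geq0\}}$, where
$p$ is a real polynomial of degree at most $d$. Let $U$ be uniform on
$Q_n=\{-1,1\}^n$. One asks for explicit nodes $x_1,\dots,x_r\in Q_n$ such that
\begin{equation}
\Big|P(p(U)\geq0)-\frac1r\sum_{a=1}^r1_{\{p(x_a)\geq0\}}\Big|\leq\varepsilon
\quad\text{for all $p$ of degree at most $d$.}\label{goal}
\end{equation}
Such a formula is called a pseudorandom generator, and $\log r$ is its seed
length. Random nodes achieve $O(d\log n+\log(1/\varepsilon))$. The problem,
studied since the work of Meka and Zuckerman \cite{MZ}, is to approach this
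explicitly, and in particular to reach a seed length polynomial in
$\log(n/\varepsilon)$ for fixed $d$.

For $d=1$ Gopalan, Kane and Meka \cite{GKM} found a nearly optimal solution.
For fixed $d\geq2$ the best seed lengths known to us are of two kinds. The first
is $\varepsilon^{-O(d)}\log n$ \cite{MZ}, improved by Kane \cite{Kan17} to
$O_d(\varepsilon^{-O(1)}\log n)$; see \cite{KR} for a subpolynomial dependence
on $1/\varepsilon$ when $d=2$. The second is
$2^{O(\sqrt{d\log n})}+\log^{O(1)}(1/\varepsilon)$, due to Servedio and Tan
\cite{ST}. None of these is polylogarithmic for $\varepsilon=1/n$. For the
Gaussian measure Kane obtained $O_{c,d}(\varepsilon^{-c}\log n)$ for every
$c>0$ \cite{Kan14}, and a polylogarithmic seed length for $d=2$ \cite{Kan15}.

We obtain a polylogarithmic seed length in every degree. Theorem \ref{first}
gives (\ref{goal}) with
\begin{equation}
\log r\leq(C\log n)^d\log^2(n/\varepsilon),\label{res1}
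\end{equation}
where $C$ is an absolute constant, and Theorem \ref{second} gives it with
\begin{equation}
\log r\leq4d\log n+C_d\log^{d+2}(1/\varepsilon).\label{res2}
\end{equation}
The second bound also holds for the Gaussian measure, with $12d$ in place of
$4d$.

To see where the Greeks enter, consider the diffusion
$dZ^j=(1-|Z^j|)\,dB^j$ in $[-1,1]^n$. It converges to a vertex, and the expected
value of a payoff $f$ at that vertex, as a function of the initial value, is
the multilinear extension of $f$. A step of size $t$ from the origin with
increment $Y$ changes this value from $g(0)$ to $g(t):=E(f(tY))$. The
derivatives of $g$ are averaged Greeks in the direction $Y$. The argument runs
as follows.

\begin{itemize}
\item Expand the threshold function into payoffs $f=e^{ip}$ with $\deg p\leq d$.

\item Write the $j$th Greek as the expectation of a signed cubature formula with
universal weights. In the squared modulus of this formula the terms of degree
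$d$ cancel. If $Y$ is accurate in degree $d-1$, the second moment can therefore
be calculated under the uniform measure, and we find
\[
|g^{(j)}(t)|\,t^{j/2}\leq5^{j/2}j!\,.
\]

\item Use the Greeks of orders up to $2m+2$ to remove the singularity at $t=0$
from the bound of order $m$. Taylor's formula then shows that a step of
\emph{constant} size has error $2^{-m}$. This sets up an induction on $d$.

\item Iterate the step by the Markov property until the walk is close to a
vertex. This proves (\ref{res1}). For (\ref{res2}), first reduce the number of
variables to a power of $1/\varepsilon$.
\end{itemize}

\begin{remark}
The second step resembles the representation of Greeks in \cite{Tei}. The iteration in the last step
is the polarizing walk of Chattopadhyay, Hatami, Hosseini and Lovett
\cite{CHHL}. Lowering a degree by the Cauchy--Schwarz inequality goes back to
Weyl; Bogdanov and Viola \cite{BV}, Lovett \cite{Lov} and Viola \cite{Vio} used
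it for generators over finite fields. Bounded independence followed by noise was
analysed through second moments by Haramaty, Lee and Viola \cite{HLV} and by
Forbes and Kelley \cite{FK}, whose results cover $e^{ip}$ for linear $p$. The
main new step here is Section \ref{greeks}.
\end{remark}

\begin{remark}
For fixed $d$ and $\varepsilon<2^{-d-1}$ the first term in (\ref{res2}) is
optimal up to the factor $4$. Indeed, if $r<\binom nd$, some non-zero
multilinear $p$ of degree $d$ vanishes at all nodes, while $p$ or $-p$ is
negative on a fraction at least $2^{-d-1}$ of the cube. We do not reach the
optimal term $\log(1/\varepsilon)$. In Gaussian space, for large $d$ and
moderate $\varepsilon$, the seed length $(d/\varepsilon)^{O(1)}\log n$ of
\cite{KM} (see also \cite{OST}) remains shorter than ours.
\end{remark}

\section{Cubature on the discrete cube}

This section collects the known tools. Throughout, $n\geq2$, $d\geq1$ and
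$0<\varepsilon\leq1/2$. We write $\log$ for the binary logarithm and put
$\ell=\lceil\log n\rceil$. Constants $C$ are absolute, constants $C_d$ depend
only on $d$, and both may change from line to line.

\begin{enumerate}
\item For $I\subset[n]=\{1,\dots,n\}$ let $\chi_I(y)=\prod_{j\in I}y_j$. Each
$f:Q_n\to\mathbb C$ is identified with its multilinear extension
$\sum_I\hat f(I)\chi_I$. Thus $f(0)=E(f(U))$ and
$\|f\|^2:=E|f(U)|^2=\sum_I|\hat f(I)|^2$.

\item If $|f|\leq1$ on $Q_n$, then every mixed derivative
$\partial_Jf=(\prod_{j\in J}\partial_j)f$ has modulus at most $1$ on
$[-1,1]^n$. Indeed it is multilinear, and at a vertex it is an average of values
of $\pm f$.

\item A \emph{phase of degree $d$} is a function $e^{ip}$ on $Q_n$, with $p$
real of degree at most $d$. Products of such phases are again of this form. The
functions $\pm\chi_I$ are phases of degree $1$, since
$y_j=e^{i\pi(1-y_j)/2}$ on $Q_n$.

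\item We write $y^V$ for the point $y$ with the signs in $V\subset[n]$ reversed.

\item A random vector has \emph{seed length} $s$ if it is computed from $s$
uniform bits in time polynomial in $n$ and $s$. Its law is then an explicit
formula with $2^s$ nodes of equal weight.
\end{enumerate}

\begin{definition}
A random vector $Y$ in $Q_n$ is a \emph{cubature formula of degree $K$} if
$E(\chi_I(Y))=0$ for $1\leq|I|\leq K$, that is, if its coordinates are uniform
and $K$-wise independent.
\end{definition}

Evaluating a random polynomial of degree less than $K$ over a field of
characteristic two gives $n$ variables which are $K$-wise independent and
uniform on a set of size $2^a$, with seed length $K\max(\ell,a)$ (see
\cite{ABI}). In particular there are cubature formulas of degree $K$ and seed
length $K\ell$.

The following theorem of \cite{CHHL} passes from one short step to a formula on
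the vertices. We include its proof. Operations on vectors are taken
coordinatewise, and $\sgn0=1$.

\begin{theorem}\label{walk}
Let $\mathcal F$ be a class of functions on $Q_n$ of modulus at most $1$, closed
under fixing variables. Let $0<\rho\leq1$, and let $Y$ be a cubature formula of
degree $1$ with $|E(f(\rho Y))-f(0)|\leq\eta$ for all $f\in\mathcal F$. With
independent copies $Y_1,\dots,Y_L$ of $Y$ put
\[
Z_0=0,\qquad Z_l=Z_{l-1}+\rho(1-|Z_{l-1}|)Y_l .
\]
Then $|E(f(\sgn Z_L))-f(0)|\leq L\eta+ne^{-L\rho^2/8}$ for all
$f\in\mathcal F$.
\end{theorem}

\begin{proof}
The walk stays in $[-1,1]^n$. Given $z$ in this cube, fix the $j$th variable of
$f$ to $\sgn z_j$ with probability $|z_j|$, independently for each $j$. The
resulting random function $f_*\in\mathcal F$ satisfies
$f(z+(1-|z|)u)=E(f_*(u))$ by multilinearity. Taking $u=\rho Y$ and $u=0$, we see
that each step changes $E(f(Z_l))$ by at most $\eta$.

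Consider one coordinate and put $w_l=1-|Z_l|$. Then
$w_l\leq w_{l-1}(1-\rho Y_l\sgn Z_{l-1})$. Since
$\frac12(\sqrt{1+\rho}+\sqrt{1-\rho})\leq1-\rho^2/8$, we obtain
$E(w_L)\leq E(\sqrt{w_L})\leq e^{-L\rho^2/8}$. As $|\partial_jf|\leq1$, rounding
to a vertex costs at most $ne^{-L\rho^2/8}$.
\end{proof}

Three classical inequalities will be needed, in Section \ref{dimension} only.
Put $\Inf_j(p)=\sum_{I\ni j}\hat p(I)^2$, so that
$\sum_j\Inf_j(p)\leq d\|p\|^2$ if $\deg p\leq d$.

\begin{theorem}\label{classical}
Let $p$ be real and multilinear of degree at most $d$ with $\|p\|=1$, and let
$G$ be a standard Gaussian vector.
\begin{enumerate}
\item (Bonami, see \cite[Chapter 9]{OD}) $E(p(U)^4)\leq9^d$.
\item (Invariance principle \cite{MOO}, see \cite[Section 11.6]{OD}) For
$\psi\in C^4(\mathbb R)$,
\[
|E\psi(p(U))-E\psi(p(G))|\leq9^d\|\psi^{(4)}\|_\infty\sum_j\Inf_j(p)^2 .
\]
\item (Carbery and Wright \cite{CW}) $P(|p(G)|\leq\eta)\leq Cd\eta^{1/d}$ for
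$\eta>0$.
\end{enumerate}
\end{theorem}

\section{Estimation of the Greeks}\label{greeks}

Fix a phase $f=e^{ip}$ of degree $d$ and a random vector $Y$ in $Q_n$, and
consider the polynomial
\[
g(t)=E(f(tY))=\sum_I\hat f(I)\,t^{|I|}E(\chi_I(Y)).
\]
Here $f(tY)$ is the value of the multilinear extension, not $e^{ip(tY)}$. For
$S\subset[n]$ we average out the variables outside $S$:
\[
f_S(y):=E(f(y_S,U_{S^c}))=\sum_{I\subset S}\hat f(I)\chi_I(y).
\]
For $j\geq1$ we define a signed cubature formula by
\begin{equation}
A_ju(y):=2^{-j}\sum_{|J|=j}\ \sum_{V\subset J}(-1)^{|V|}u(y^V)
=\sum_{|V|\leq j}\mu_V\,u(y^V).\label{signed}
\end{equation}
The weights $\mu_V$ depend only on $n$, $j$ and $V$, and
$\sum_V|\mu_V|\leq n^j$. Applied to $u=\chi_I$, the term belonging to $J$ gives
$\chi_I$ if $J\subset I$ and $0$ otherwise. Hence
$A_j\chi_I=\binom{|I|}j\chi_I$.

Let $0\leq t\leq1$, and let $S$ contain each index with probability $t$,
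independently of the other indices and of $Y$. Since $P(I\subset S)=t^{|I|}$,
the Greeks are given by
\begin{equation}
\frac{t^j}{j!}\,g^{(j)}(t)=E(A_jf_S(Y)).\label{greek}
\end{equation}

\begin{example}
For $j=1$ we have $A_1u(y)=\sum_l\frac12(u(y)-u(y^{\{l\}}))$. If $d=2$, then
$f_S=e^{ip_S}u_S$, where $p_S$ consists of the quadratic monomials of $p$ inside
$S$ and $u_S$ is an average of phases of degree $1$. Reversing $y_l$ changes
$p_S$ by $y_l$ times a linear form. So each term of $|A_1f_S|^2$ is an average
of phases of degree $1$ once two variables are fixed, whatever the rank and the
size of $p$.
\end{example}

The example suggests the hypothesis to impose on $Y$.

\begin{definition}
The vector $Y$ \emph{satisfies $H(d,k)$} if
$|E(F(Y))-E(F(U))|\leq n^{-4k}$ for every $F$ with the following property: for
some set $J$ of at most $2k$ indices, $F$ agrees with a phase of degree $d-1$ on
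each subcube $\{y_J=a\}$. The phase may depend on $a$.
\end{definition}

\begin{proposition}\label{bound}
If $Y$ satisfies $H(d,k)$, then
\[
\frac{|g^{(j)}(t)|}{j!}\leq\Big(\frac5t\Big)^{j/2}
\qquad\text{for }1\leq j\leq k,\quad0<t\leq\tfrac14 .
\]
\end{proposition}

\begin{proof}
We have $g^{(j)}(t)/j!=\sum_{|J|=j}E(\chi_J(Y)\partial_Jf(tY))$, which has
modulus at most $n^j$. This proves the claim for $t\leq n^{-2}$. From now on let
$t\geq n^{-2}$.

Fix $S$, and sets $V,V'$ of at most $j$ indices each. With an independent copy
$U'$ of $U$,
\[
f_S(y^V)\overline{f_S(y^{V'})}
=E\exp\Big(i\,p\big((y^V)_S,U_{S^c}\big)
-i\,p\big((y^{V'})_S,U'_{S^c}\big)\Big).
\]
Fix $U$, $U'$ and the variables $y_l$ with $l\in V\cup V'$. A monomial of degree
$d$ in the remaining variables can only come from a term $\hat p(I)\chi_I$ with
$I\subset S\setminus(V\cup V')$. Such a term has the same value in both copies
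of $p$, and cancels. The product is therefore an average of functions to which
$H(d,k)$ applies. Expanding the square of (\ref{signed}) gives, for each fixed
$S$,
\[
E|A_jf_S(Y)|^2\leq\|A_jf_S\|^2+n^{2j}n^{-4k}\leq\|A_jf_S\|^2+t^j .
\]
Now average over $S$. Since $\sum_I|\hat f(I)|^2=1$,
$\binom{|I|}j\leq2^{|I|}$ and $4t\leq1$,
\[
E\|A_jf_S\|^2=\sum_{|I|\geq j}\binom{|I|}j^2t^{|I|}|\hat f(I)|^2\leq(4t)^j .
\]
Thus $E|A_jf_S(Y)|^2\leq(5t)^j$, and the claim follows from (\ref{greek}) by the
Cauchy--Schwarz inequality.
\end{proof}

This bound blows up at $t=0$, which is the point about which we want to expand.
But the singularity is $t^{-j/2}$ rather than $t^{-j}$, so it disappears after
about $j/2$ integrations.

\begin{lemma}\label{removal}
Let $m\geq1$. If $Y$ satisfies $H(d,2m+2)$, then $|g^{(m)}(t)|\leq400^m\,m!$
for $0\leq t\leq1/4$.
\end{lemma}

\begin{proof}
Put $k=2m+2$. Taylor's formula for $g^{(m)}$ at the point $1/4$ reads
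\begin{align*}
\frac{g^{(m)}(t)}{m!}
={}&\sum_{j=m}^{k-1}\binom jm\frac{g^{(j)}(1/4)}{j!}\Big(t-\frac14\Big)^{j-m}\\
&+(m+2)\binom km\int_{1/4}^t\frac{g^{(k)}(s)}{k!}(t-s)^{m+1}\,ds .
\end{align*}
By Proposition \ref{bound} the sum has modulus at most
\[
\sum_{j=m}^{2m+1}2^j20^{j/2}4^{m-j}=4^m\sum_{j=m}^{2m+1}5^{j/2}\leq5\cdot20^m .
\]
In the integral $|t-s|\leq s$, so the integrand is bounded by $5^{m+1}$. With
$\binom km\leq4^{m+1}$, the remainder is at most $5(m+2)20^m$. The total is at
most $(5m+15)20^m\leq400^m$.
\end{proof}

We can now estimate the error of one step.

\begin{theorem}\label{step}
Let $m\geq1$, and let $Y$ be a cubature formula of degree
$K\geq8m(24\ell)^{d-1}$. Then every phase $f$ of degree $d$ satisfies
\[
|E(f(2^{-10d}Y))-f(0)|\leq2^{-m}.
\]
\end{theorem}

\begin{proof}
We use induction on $d$, for all $m$ at once. Obtain $Y'$ from $Y$ by keeping
each coordinate with probability $\rho=2^{-10(d-1)}$ and otherwise replacing it
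by a uniform sign, all choices being independent. Then
$E(\chi_I(Y'))=\rho^{|I|}E(\chi_I(Y))$. So $Y'$ is a cubature formula of degree
$K$, and $E(u(tY'))=E(u(t\rho Y))$ for every multilinear $u$.

We claim that $Y'$ satisfies $H(d,k)$ with $k=2m+2\leq4m$. For $d=1$ the
functions in question depend on at most $2k\leq K$ variables, and are integrated
exactly. For $d\geq2$ the induction hypothesis, with $24\ell m$ in place of $m$,
says that $Y'$ integrates phases of degree $d-1$ up to $2^{-24\ell m}$. The
indicator
\[
1_{\{y_J=a\}}=2^{-|J|}\sum_{I\subset J}\chi_I(a)\chi_I(y)
\]
is an average of phases of degree $1$. A function $F$ as in $H(d,k)$ is thus a
sum of at most $4^k$ averages of phases of degree $d-1$. It is integrated up to
$4^k2^{-24\ell m}\leq n^{-4k}$, because $2k+4k\ell\leq24\ell m$. This proves the
claim.

Let $g(t)=E(f(tY'))$. The derivatives of $g$ of orders $1,\dots,K$ vanish at
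$0$. Taylor's formula and Lemma \ref{removal} give
$|g(2^{-10})-g(0)|\leq(400/1024)^m\leq2^{-m}$.
\end{proof}

\section{Cubature formulas for threshold functions}

We pass from phases to threshold functions by Fourier expansion, as is done for
$d=1$ in \cite{GKM}.

\begin{lemma}\label{fourier}
A threshold function of degree $d$ on $Q_n$ is a combination $\sum_ac_af_a$ of
phases of degree $d$ with $\sum_a|c_a|\leq2^{4d\ell}$.
\end{lemma}

\begin{proof}
Let $N$ be the number of monomials $\chi_I$ with $|I|\leq d$, so that
$3\leq N\leq(n+1)^d$. Consider the coefficient vectors of those $p$ which
satisfy $p\geq0$ where the given function is $1$, and $p\leq-1$ elsewhere. They
form a non-empty polyhedron in $\mathbb R^N$, which has a vertex because the
$\chi_I$ are linearly independent. By Cramer's rule we may therefore take $p$
with integer coefficients of modulus at most $N!$. Then $|p|\leq w:=N^N$.

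On $\mathbb Z/(2w+1)$ the indicator of $\{0,\dots,w\}$ has Fourier coefficients
with $|c_0|\leq1$ and $|c_a|\leq1/(2|a|)$ for $0<|a|\leq w$. Hence
\[
1_{\{p\geq0\}}=\sum_{|a|\leq w}c_ae^{2\pi iap/(2w+1)},\qquad
\sum_a|c_a|\leq2+N\ln N\leq N^2\leq2^{4d\ell}.\qedhere
\]
\end{proof}

\begin{theorem}\label{first}
For each integer $\kappa\geq1$ there is a random vector $X$ in $Q_n$ of seed
length at most
\[
(C\log n)^d\big(\kappa\log n+\log(1/\varepsilon)\big)\log(n/\varepsilon)
\]
such that $|E(f(X))-E(f(U))|\leq\varepsilon$ for every phase $f$ of degree $d$,
and for every $f=F(f_1,\dots,f_\kappa)$ with threshold functions
$f_1,\dots,f_\kappa$ of degree $d$ and arbitrary $F:\{0,1\}^\kappa\to[0,1]$.
\end{theorem}

\begin{proof}
The class of these functions is closed under fixing variables. Write
$F(f_1,\dots,f_\kappa)$ as a combination of the products of factors $f_l$ and
$1-f_l$. By Lemma \ref{fourier} it is a combination of phases of degree $d$ with
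total weight at most $(1+2\cdot2^{4d\ell})^\kappa\leq2^{6d\ell\kappa}$. Put
\[
\rho=2^{-10d},\qquad L=\lceil8\rho^{-2}\ln(2n/\varepsilon)\rceil,\qquad
m=6d\ell\kappa+\lceil\log(2L/\varepsilon)\rceil,
\]
and let $Y$ be a cubature formula of degree $K=8m(24\ell)^{d-1}$ and seed length
$K\ell$. By Theorem \ref{step} the hypothesis of Theorem \ref{walk} holds with
$\eta=\varepsilon/(2L)$, so $X=\sgn Z_L$ has error at most $\varepsilon$. It
uses $LK\ell$ random bits, which is within the stated bound. The walk is
computed exactly with dyadic rationals of $O(dL)$ digits.
\end{proof}

\section{Reduction of the dimension}\label{dimension}

Let $q\geq2$ be a power of two. Let the pairs $(h(j),\sigma_j)$, $j\in[n]$, be
uniform on $[q]\times\{-1,1\}$ and $4d$-wise independent. With an independent
uniform $z\in Q_q$ put
\begin{equation}
W_j=\sigma_jz_{h(j)},\qquad j\in[n].\label{hash}
\end{equation}
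We shall show that $W$ can replace $U$ as soon as $q$ is a large power of
$1/\varepsilon$. The plan, hashing combined with a regularity lemma and an
invariance principle, is that of \cite{MZ}. There the blocks $h^{-1}(b)$ receive
independent seeds. Here they share $\sigma$, and each receives only one bit of
its own.

Call $p$ \emph{$\tau$-flat} if $\Inf_j(p)\leq\tau\|p\|^2$ for all $j$. The first
lemma is a variant of the regularity lemma of \cite{DSTW}.

\begin{lemma}\label{tree}
Let $\deg p\leq d$. As long as the current polynomial is not $\tau$-flat, take
the first index $j$ violating flatness and fix the $j$th variable to $U_j$. The
number $T$ of steps satisfies $P(T>D)\leq\varepsilon$, where
\[
D=\lceil2^{d+1}/\tau\rceil\,\lceil4\cdot9^d\ln(1/\varepsilon)\rceil .
\]
\end{lemma}

\begin{proof}
We may assume $\|p\|=1$. Put $\Phi(p)=\sum_I2^{|I|}\hat p(I)^2\leq2^d$. Fixing
the $j$th variable at random lowers the mean of $\Phi$ by
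$\sum_{I\ni j}2^{|I|-1}\hat p(I)^2\geq\Inf_j(p)$. If $p_l$ denotes the
polynomial after $l$ steps, it follows that
\[
E(p(U)^2T)=\sum_{l\geq0}E\big(\|p_l\|^21_{\{T>l\}}\big)\leq2^d/\tau .
\]
With $D_0=\lceil2^{d+1}/\tau\rceil$ we get
$E(p(U)^21_{\{T\leq D_0\}})\geq1/2$. The inequalities of Cauchy--Schwarz and
Bonami give $P(T\leq D_0)\geq1/(4\cdot9^d)$. The same bound applies afresh to
the current polynomial after every $D_0$ steps.
\end{proof}

\begin{lemma}\label{smooth}
Let $p$ be $\tau$-flat, with $\deg p\leq d$ and $\|p\|=1$. If the first three
derivatives of $\psi$ are bounded by $M$, then
\[
|E\psi(p(W))-E\psi(p(U))|\leq C_dM(\tau+1/q)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $B\subset[q]$ contain each element independently with probability $t$. Put
$\xi_j=W_j$ if $h(j)\in B$, and $\xi_j=U_j$ otherwise. We bound the derivative
of $\Psi(t)=E\psi(p(\xi))$ on $[0,1]$.

Take independent copies $z',U'$ of $z,U$, and put $V_j^1=\sigma_jz'_{h(j)}$ and
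$V_j^0=U'_j$. For $b\in[q]$ and $\nu\in\{0,1\}$, let $\Delta_b^\nu$ be the
change of $p(\xi)$ when the coordinates in $h^{-1}(b)$ are replaced by those of
$V^\nu$. Given $(h,\sigma)$ the blocks of $\xi$ are independent, and the law of
each is affine in $t$. Therefore
\[
\Psi'(t)=\sum_bE\big(\psi(p(\xi)+\Delta_b^1)-\psi(p(\xi)+\Delta_b^0)\big).
\]
Let $\Lambda_b^\nu=\sum_{h(j)=b}(V_j^\nu-\xi_j)\partial_jp(\xi)$ be the linear
part of $\Delta_b^\nu$. Writing $E'$ for the average over $z'$ and $U'$, put
\[
R_1=\sum_bE'(\Delta_b^1-\Delta_b^0),\qquad
R_2=\sum_bE'\big((\Lambda_b^1)^2-(\Lambda_b^0)^2\big).
\]
Taylor's formula at $p(\xi)$ gives
\begin{equation}
\frac{|\Psi'(t)|}M\leq\|R_1\|_2+\|R_2\|_2+\sum_{b,\nu}
\Big(\|\Delta_b^\nu-\Lambda_b^\nu\|_2\|\Delta_b^\nu+\Lambda_b^\nu\|_2
+\|\Delta_b^\nu\|_2\|\Delta_b^\nu\|_4^2\Big).\label{taylor}
\end{equation}
Expand $p$ into monomials. Each second or fourth moment on the right becomes a
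sum of terms involving at most $4d$ of the pairs $(h(j),\sigma_j)$. To estimate
these moments we may thus assume that the pairs are fully independent.

Put $\omega_j=W_j\xi_j$ and $\theta_j^\nu=V_j^\nu\xi_j$. Given $(B,z,z')$, the
vector $\xi$ is now uniform and independent of $(h,\omega,\theta^0,\theta^1)$.
With $I_b=I\cap h^{-1}(b)$ we have
\[
\Delta_b^\nu=\sum_I\hat p(I)\chi_I(\xi)\big(\chi_{I_b}(\theta^\nu)-1\big),
\qquad
\Lambda_b^\nu=\sum_I\hat p(I)\chi_I(\xi)\sum_{j\in I_b}(\theta_j^\nu-1).
\]
The two coefficients of $\chi_I(\xi)$ vanish if $I_b$ is empty, and agree if
$|I_b|=1$. By orthogonality,
\[
\|\Delta_b^\nu\|_2^2+\|\Lambda_b^\nu\|_2^2\leq C_d/q,\qquad
\|\Delta_b^\nu-\Lambda_b^\nu\|_2^2\leq C_d/q^2 .
\]
By Bonami's inequality and flatness,
\[
\|\Delta_b^\nu\|_4^4\leq9^dE\Big(4\sum_{h(j)=b}\Inf_j(p)\Big)^2
\leq C_d(\tau/q+1/q^2).
\]
The sum in (\ref{taylor}) is thus at most $C_d(\tau+1/q)^{1/2}$. Next,
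\[
R_1=\sum_I\hat p(I)\chi_I(\xi)\sum_{b:\,|I_b|\in\{2,4,\dots\}}\chi_{I_b}(\omega),
\]
and the inner sum vanishes if $h$ is injective on $I$. Hence
$\|R_1\|_2^2\leq C_d/q$.

For $R_2$ put $a_j=\xi_j\partial_jp(\xi)$ and $v_j=\omega_je_{h(j)}$, where
$e_1,\dots,e_q$ is the standard basis of $\mathbb R^q$. Carrying out $E'$ yields
$R_2=\sum_{j\neq k}a_ja_k\langle v_j,v_k\rangle$. Given $(B,\xi)$, the $v_j$ are
independent with mean $\bar v=1_B/q$, and $u_j=v_j-\bar v$ has covariance at
most $\mathrm{Id}/q$. With $A=\sum_ja_j$ and $\Gamma=\sum_ja_j^2$,
\[
R_2=|\bar v|^2(A^2-\Gamma)+2\sum_ja_j(A-a_j)\langle\bar v,u_j\rangle
+2\sum_{j<k}a_ja_k\langle u_j,u_k\rangle .
\]
All summands are conditionally orthogonal. Moreover $|\bar v|^2\leq1/q$,
$E\langle\bar v,u_j\rangle^2\leq1/q^2$ and
$E\langle u_j,u_k\rangle^2\leq1/q$. Hence
$\|R_2\|_2^2\leq CE((A^2+\Gamma)^2)/q$. This is at most $C_d/q$, because
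Bonami's inequality gives $E(A^4)\leq9^dd^4$ and
$\|\Gamma\|_2\leq\sum_j\|a_j\|_4^2\leq3^dd$.
\end{proof}

\begin{proposition}\label{reduction}
If $q\geq\varepsilon^{-C_d}$, then
$|P(p(W)\geq0)-P(p(U)\geq0)|\leq\varepsilon$ for all $p$ of degree at most $d$.
\end{proposition}

\begin{proof}
Let $\varphi$ be the indicator of $[0,\infty)$ or of $(-\infty,0)$. After
rescaling $\varepsilon$, it suffices to prove
$E\varphi(p(W))\geq E\varphi(p(U))-C_d\varepsilon$ in both cases. Put
$\eta=\varepsilon^d$ and $\tau=\eta^6\varepsilon^2$. Lemma \ref{tree} provides
disjoint subcubes $\{y_H=a\}$ with $|H|\leq D\leq\varepsilon^{-C_d}$, of total
measure at least $1-\varepsilon$, on each of which $p$ equals a $\tau$-flat
polynomial $p_*$ in the variables outside $H$. It is enough to show for each of
them that
\begin{equation}
E\big(1_{\{W_H=a\}}\varphi(p_*(W))\big)\geq
2^{-|H|}\big(E\varphi(p_*(U))-C_d\varepsilon\big).\label{leaf}
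\end{equation}

The event $\mathcal I$ that $h$ is injective on $H$ has probability at least
$1-D^2/q$. Given $(h,\sigma)\in\mathcal I$, the event $W_H=a$ has probability
$2^{-|H|}$. This settles the case $p_*=0$, so let $\|p_*\|=1$. Choose a smooth
$\psi$ with $0\leq\psi\leq\varphi$, equal to $\varphi$ outside $[-\eta,\eta]$,
whose first three derivatives are bounded by $C\eta^{-3}$. Parts (2) and (3) of
Theorem \ref{classical}, applied with a bump function of width $\eta$, give
$P(|p_*(U)|\leq\eta)\leq C_d(\eta^{1/d}+\tau\eta^{-4})\leq C_d\varepsilon$.
Together with Lemma \ref{smooth} this shows
\begin{equation}
E\psi(p_*(W))\geq E\varphi(p_*(U))-C_d\varepsilon .\label{uncond}
\end{equation}

It remains to account for the conditioning on $W_H=a$. For fixed $(h,\sigma)$
write $p_*(W)=R(z)$, a polynomial of degree at most $d$ on $Q_q$. On
$\mathcal I$, obtain $\tilde z$ from $z$ by setting
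$\tilde z_{h(j)}=\sigma_ja_j$ for $j\in H$. The left side of (\ref{leaf}) is at
least $2^{-|H|}E(1_{\mathcal I}\psi(R(\tilde z)))$.

Expand $R=\sum_{J\subset h(H)}\chi_JR_J$, with $R_J$ free of the variables in
$h(H)$. At most $(D+1)^d$ terms occur, and
$|R(\tilde z)-R(z)|\leq2\sum_{J\neq\emptyset}|R_J(z)|$. Consequently
\[
E_z|R(\tilde z)-R(z)|^2\leq4(D+1)^d\sum_{j\in H}\Inf_{h(j)}(R).
\]
For $j\in H$, the mean of $\Inf_{h(j)}(R)$ over $(h,\sigma)$ is
\[
E\Big(\sum_I\hat p_*(I)\chi_I(W)\,
1_{\{|I\cap h^{-1}(h(j))|\text{ odd}\}}\Big)^2\leq\frac dq .
\]
Indeed, each term of the square involves at most $2d+1$ pairs, so the mixed
terms vanish, and only sets $I$ with $j\notin I$ occur. Replacing
$1_{\mathcal I}\psi(R(\tilde z))$ by $\psi(R(z))$ therefore changes the
expectation by at most
\[
D^2/q+C\eta^{-3}\big(d(D+1)^{d+1}/q\big)^{1/2},
\]
which is at most $\varepsilon$ for $q\geq\varepsilon^{-C_d}$. Now (\ref{leaf})
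follows from (\ref{uncond}).
\end{proof}

\begin{theorem}\label{second}
There is a random vector $X$ in $Q_n$ of seed length at most
\[
4d\log n+C_d\log^{d+2}(1/\varepsilon)
\]
such that $|P(p(X)\geq0)-P(p(U)\geq0)|\leq\varepsilon$ for every real polynomial
$p$ of degree at most $d$.
\end{theorem}

\begin{proof}
Take $q$ as in Proposition \ref{reduction} for the error $\varepsilon/2$, with
$\log q\leq C_d\log(1/\varepsilon)$. The pairs $(h(j),\sigma_j)$ need
$4d\max(\ell,1+\log q)$ bits. For fixed $(h,\sigma)$, the function
$z\mapsto1_{\{p(W)\geq0\}}$ is a threshold function of degree $d$ on $Q_q$. So
we may replace $z$ in (\ref{hash}) by the vector of Theorem \ref{first} in
dimension $q$, with $\kappa=1$ and error $\varepsilon/2$. Its seed length is at
most $(C\log q)^d\log^2(2q/\varepsilon)\leq C_d\log^{d+2}(1/\varepsilon)$. Each
coordinate of the walk can be computed separately, and at most $n$ of them are
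needed.
\end{proof}

\section{Applications}

\subsection{Example for the Gaussian measure}

Let $G$ be a standard Gaussian vector in $\mathbb R^n$, and let $p$ be any real
polynomial of degree at most $d$, not necessarily multilinear. Replace the
coordinates of $G$, one at a time, by $M^{-1/2}$ times a sum of $M$ independent
signs. On a coordinate line the set $\{p\geq0\}$ is a union of at most $d+1$
intervals. By the Berry--Esseen theorem each replacement changes the probability
of this set by at most $2(d+1)M^{-1/2}$. With
$M=\lceil(4(d+1)n/\varepsilon)^2\rceil$ the total change is at most
$\varepsilon/2$.

We are left with a threshold function of degree $d$ on $Q_{nM}$. Theorem
\ref{second} thus yields an explicit formula with equal weights and
\[
r\leq n^{12d}\exp\big(C_d\log^{d+2}(1/\varepsilon)\big)
\]
nodes in $\mathbb R^n$, which gives $P(p(G)\geq0)$ up to $\varepsilon$ for all
such $p$. For fixed $d$, each node is computed in time polynomial in
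$n/\varepsilon$.

\subsection{Example for polynomials modulo an integer}

Let $p$ have integer coefficients and degree at most $d$, in variables with
values in $\{0,1\}$, and let $M\geq2$. After the substitution
$x_j=(1-y_j)/2$, the functions $e^{2\pi iap/M}$ are phases of degree $d$. Apply
Theorem \ref{first} with error $\varepsilon/\sqrt M$. By Parseval's identity,
the law of $p$ modulo $M$ is then reproduced up to $\varepsilon$ in total
variation, with seed length
\[
(C\log n)^d\log^2(nM/\varepsilon).
\]
The modulus may be composite. For a fixed prime modulus, fixed degree and fixed
error, a seed length $O(\log n)$ was obtained in \cite{LMS}.

\subsection{Example for approximate counting}

Evaluating $p$ at all nodes of Theorem \ref{second} approximates
$P(p(U)\geq0)$ deterministically up to $\varepsilon$, with
$n^{O(d)}\exp(C_d\log^{d+2}(1/\varepsilon))$ arithmetic operations. De and
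Servedio \cite{DS} gave an algorithm with running time
$O_{d,\varepsilon}(1)\,n^{O(d)}$, which works with the coefficients of $p$. Here
the dependence on $1/\varepsilon$ is quasi-polynomial, and only the sign of $p$
at a fixed set of points is used.

\end{document}
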